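\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{state}{Theorem}

\def\<{\langle}
\def\>{\rangle}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\l{\lambda}
\def\La{\Lambda}
\def\pa{\partial}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\PP{\mathbb P}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\R{\widetilde R}
\def\W{\widetilde W}
\def\I{\mathcal I}
\def\Pc{\mathcal P}
\def\A{\mathcal A}
\def\Lc{\mathcal L}
\def\Oc{\mathcal O}
\def\M{\mathcal M}
\def\CC{\mathsf C}
\def\ii{\mathbf i}
\def\ch{\operatorname{ch}}
\def\Ind{R\!\operatorname{Ind}}
\def\Sym{\operatorname{Sym}}
\def\fl#1{\lfloor #1\rfloor}

\begin{document}
\title[]{The Cherednik kernel and positivity for Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positivity theorem for the Macdonald polynomials of an arbitrary
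reduced root system, with both parameters free. After multiplication by an
explicit product, $P_\mu(q,t)$ is a combination of Weyl characters with
coefficients in $\N[[q,t]]$. At $q=0$ these coefficients give the generalized
exponents and Lusztig's $t$--analogues of weight multiplicities; at $t=0$ they
are the graded multiplicities of local Weyl modules. We also show that the
Cherednik kernel pairs every nonsymmetric Macdonald polynomial positively with
every integrable affine character of positive level. The proofs realize
Macdonald polynomials as Hilbert numerators of modules built from logarithmic
forms on Bott--Samelson varieties.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra of rank $n$, with root system $R$,
Weyl group $W$, weight lattice $P$ and irreducible characters
$\chi_\l=\ch V_\l$. Kostant's generalized exponents \cite{kostant} are the
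degrees in which $V_\l$ occurs among the functions on the nilpotent cone. By
\cite{hesselink}, their generating function is the case $\mu=0$ of Lusztig's
polynomials $K_{\l\mu}(t)$, which can be defined by
\begin{equation}\label{lusztig}
\frac{W_\mu(t)\,P_\mu(0,t)}{\prod_{\a\in R}(1-te^\a)}
=\sum_\l K_{\l\mu}(t)\,\chi_\l .
\end{equation}
Here $P_\mu(q,t)$ is the Macdonald polynomial of a dominant weight $\mu$, and
$W_\mu(t)$ is the Poincar\'e polynomial of the stabilizer of $\mu$. The
$K_{\l\mu}(t)$ have nonnegative coefficients \cite{lusztig,broer}.

Ion \cite{ion} expressed the generalized exponents through the Fourier
coefficients of the Cherednik kernel
$$
K=\prod_{\a\in R^+}\prod_{j\ge0}
\frac{(1-q^je^\a)(1-q^{j+1}e^{-\a})}{(1-tq^je^\a)(1-tq^{j+1}e^{-\a})},
$$
and computed these coefficients on several Weyl group orbits by means of
Demazure--Lusztig operators. His computation holds for all $q$, but the
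exponents, and with them positivity, appear only at $q=0$. A second positivity
theorem holds at $t=0$, where $P_\mu(q,0)$ is the graded character of a local
Weyl module \cite{iondem,chariion,lnsss}. Recent work relates the two
specializations in the classical types \cite{ckl,gill}. When both parameters
are present there are signs: already for $\mathfrak{sl}_2$ one has
$P_\a=\chi_\a+(q-t)/(1-qt)$. In type $A$ they are removed by a plethystic
substitution, by Haiman's theorem \cite{haiman}, but that substitution is
special to symmetric functions.

Our purpose is to prove a two--parameter positivity theorem for all $\g$ which
contains both specializations. Write $(x;q)_\infty=\prod_{j\geq0}(1-xq^j)$ and
$\N=\{0,1,2,\dots\}$. All rational functions of $q$ and $t$ are expanded at
$q=t=0$.

\begin{state}\label{main1}
For a dominant weight $\mu$, define $\mathsf K_{\l\mu}(q,t)$ by
$$
\frac{W_\mu(t)\,P_\mu(q,t)}
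{(qt;q)_\infty^n\prod_{\a\in R}(te^\a;q)_\infty}
=\sum_\l \mathsf K_{\l\mu}(q,t)\,\chi_\l .
$$
Then $\mathsf K_{\l\mu}(q,t)\in\N[[q,t]]$ for all $\l$.
\end{state}

At $q=0$ this identity is (\ref{lusztig}). At $t=0$ its left hand side is
$P_\mu(q,0)$.

Our second result concerns the nonsymmetric Macdonald polynomials $E_\l(q,t)$
and the kernel itself. Let $\R^+$ be the set of positive real roots of the
untwisted affine Lie algebra $\hat\g$, put $e^\d=q$, and let
$$
\Sigma=(qt;q)_\infty^{-n}\prod_{\b\in\R^+}(1-te^\b)^{-1}.
$$
If $L$ is an irreducible integrable $\hat\g$--module with highest weight
$\nu+r\La_0$, write the character of its restricted dual $L^\vee$ as
$e^{-r\La_0}\Theta_L$. Thus $\Theta_L=\ch V_\nu^*+O(q)$. The constant term of
$f$ is denoted by $[f]$.

\begin{state}\label{main2}
Let $\l\in P$ be any weight.
\begin{enumerate}
\item[(a)] The coefficient of every $e^\gamma$ in $E_\l(q,t)\,\Sigma$ lies in
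$\N[[q,t]]$.
\item[(b)] For every $L$ as above of level $r\geq1$,
$$
\frac{(q;q)_\infty^n}{(qt;q)_\infty^n}\,
\big[K\,E_\l(q,t)\,\Theta_L\big]\in\N[[q,t]].
$$
\end{enumerate}
\end{state}

For $\l=0$, part (b) is the positivity of the affine generalized exponents,
which follows from \cite{fgt,slofstra}. For $\l$ dominant and $q=0$ the series
in (b) is $K_{\nu\l}(t)$.

Both theorems come from one construction. We produce an Iwahori--equivariant
module $\M_\l$, over the ring of functions on the pronilpotent radical of the
Iwahori subalgebra, whose character is $E_\l\Sigma$ and whose relevant higher
cohomology vanishes (Theorem \ref{limit}). It is a limit of Koszul complexes of
twisted logarithmic forms on Bott--Samelson varieties. The twist depends on a
real weight, and the vanishing is proved by moving this weight across walls.
The induction starts from a vanishing theorem of Broer \cite{broer} for
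Theorem \ref{main1}, and from one of Slofstra \cite{slofstra} for Theorem
\ref{main2}(b). It does not give a combinatorial rule for the coefficients,
and it does not imply Haiman's theorem.

Several earlier ideas enter. Braverman, Finkelberg and Shiraishi \cite{bfs}
obtained Macdonald polynomials of type $A$ as Euler characteristics of twisted
forms on Laumon spaces, and conjectured an analogue in all types. The products
in Theorem \ref{main1} occur in superconformal indices, which are expected to
be characters of filtered vertex algebra modules \cite{grry,song}. Our
complexes are modelled on the Hodge filtration of Verma modules, for which
vanishing in finite type is due to Davis and Vilonen \cite{dv}, and on the
braid group action of \cite{br}; no result of these two papers is used. The
wall--crossing parallels Yee's computation of signatures \cite{yee}.
Demazure--Lusztig operators involving integer parts appear in \cite{kw,ssv}.

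\section{Preliminaries}

\subsection{}
The real weights of $\hat\g$ form the space
$\h^*_{\mathbb R}\oplus\mathbb R\La_0\oplus\mathbb R\d$. Its invariant form is
$$|x+\kappa\La_0+d\d|^2=|x|^2+2\kappa d,$$
and $\kappa$ is the level. Let $\widehat P=P\oplus\Z\La_0\oplus\Z\d$. The simple
roots $\a_0,\dots,\a_n$ span the lattice $\widehat Q=Q\oplus\Z\d$ and the monoid
$\widehat Q_+$. The affine Weyl group $\W$ is generated by $s_0,\dots,s_n$.

For a real weight $\La$ and $\b\in\R^+$ put $a_\b(\La)=-\<\La,\b^\vee\>$. For a
word $\ii=(i_1,\dots,i_l)$ put
$$
w(\ii)=s_{i_1}\cdots s_{i_l},\qquad
\b_k=s_{i_1}\cdots s_{i_{k-1}}(\a_{i_k}),\qquad
a_k=-\<\La,\b_k^\vee\> .
$$
We write $\ii'=(i_2,\dots,i_l)$. The numbers attached to $(\ii',s_{i_1}\La)$
are $a_2,\dots,a_l$.

Call $\La$ \emph{regular} if it has positive level and no $a_\b(\La)$ vanishes.
There is then a unique $w_\La\in\W$ such that $w_\La^{-1}\La$ is dominant. The
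set $\Pi(\La)=\{\b\in\R^+\mid a_\b(\La)>0\}$ equals $\{\b_1,\dots,\b_l\}$ for
every reduced word of $w_\La$. A regular weight is \emph{admissible} if
$a_\b(\La)\notin\Z$ for all $\b\in\Pi(\La)$. It is \emph{generic} if in addition
$a_\b(\La)/a_{\b'}(\La)$ is irrational for all $\b\ne\b'$ in $\Pi(\La)$.
Admissible weights form an open set, in which the generic ones are dense.

\subsection{}
We refer to \cite{kumar} for Kac--Moody groups. Let $\I$ be the proalgebraic
Borel subgroup attached to the \emph{negative} roots of $\hat\g$, with
character group $\widehat P$. Let $\Pc_i\supset\I$ be the minimal parabolic
subgroups, and $\Pc$ the parabolic subgroup generated by $\Pc_1,\dots,\Pc_n$.
Then $\Pc/\I=G/B$ is the flag variety of $\g$.

Let $\n$ be the Lie algebra of the prounipotent radical of $\I$, and $S$ the
symmetric algebra of its continuous dual. We view $\n$ as $\operatorname{Spec}S$.
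All $\I$--modules are rational and carry an additional grading, recorded by
$t$. The shift $\<1\>$ multiplies characters by $t$. With $\n^*$ in degree one
we have $\ch S=\Sigma$. The one--dimensional module of weight $\eta$ is
$\C_\eta$.

\subsection{}\label{functors}
We treat two derived functors at the same time.
\begin{enumerate}
\item[(I)] $J=\{1,\dots,n\}$ and $\Phi(M)=\Ind_\I^\Pc M$.
\item[(II)] $J=\{0,\dots,n\}$ and $\Phi(M)=R\!\operatorname{Hom}_\I(\C,L^\vee\otimes M)$,
where $L$ is as in Theorem \ref{main2}(b).
\end{enumerate}
In both cases $\Phi$ factors through $\Ind_\I^{\Pc_i}$ for every $i\in J$. This
follows from transitivity of induction in case (I), and from Frobenius
reciprocity and the tensor identity in case (II). A weight is
\emph{$J$--dominant} if it is nonnegative on $\a_i^\vee$ for all $i\in J$.

\begin{Thm}[\cite{broer}, \cite{slofstra}]\label{base}
If $\eta\in\widehat P$ is $J$--dominant, then $\Phi(S\otimes\C_\eta)$ has no
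cohomology in positive degrees.
\end{Thm}

In case (I), $S$ is the tensor product of a $G$--module with the ring of
functions on the nilradical of $\operatorname{Lie}B$. The statement is then
Broer's vanishing theorem for dominant line bundles on $T^*(G/B)$. In case (II)
it is Slofstra's theorem, stated by him for the relative Lie algebra cohomology
of the positive Borel subalgebra; the Chevalley involution converts one form
into the other.

The Euler characteristic of $\Phi(M)$ is
\begin{equation}\label{eulerI}
\sum_{w\in W}w\Big(\frac{\ch M}{\prod_{\a\in R^+}(1-e^{-\a})}\Big)
\end{equation}
in case (I). In case (II) it is the coefficient of $e^0$ in
\begin{equation}\label{eulerII}
(q;q)^n_\infty\prod_{\b\in\R^+}(1-e^\b)\cdot\ch L^\vee\cdot\ch M .
\end{equation}

\section{The Cherednik kernel}

\subsection{}\label{mac}
We have $K=\prod_{\b\in\R^+}(1-e^\b)/(1-te^\b)$, a series supported on
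$\widehat Q_+$ with coefficients in $\Z[t]$. The constant term $[f]$ is taken
with respect to $P$, so it is a series in $q$ and $t$. Its coefficient of $q^0$
is denoted by $[f]_0$.

For $\gamma\in P$ let $\gamma_+$ be the dominant weight in $W\gamma$. Write
$\gamma<\l$ if $\gamma_+$ is below $\l_+$ in the dominance order, or if
$\gamma_+=\l_+$ and $\gamma$ precedes $\l$ in the Bruhat order of the orbit, in
which $\l_+$ is the minimum. In the second case $\gamma-\l$ is a sum of positive
roots. By \cite[\S5.2]{macbook} there are unique
$$
E_\l=e^\l+\sum_{\gamma<\l}c_{\l\gamma}(q,t)\,e^\gamma
\qquad\text{with}\qquad
[K E_\l\overline{E_\gamma}]=0\quad(\gamma\neq\l),
$$
where the bar inverts $q$, $t$ and the $e^\gamma$. For $\mu$ dominant, $P_\mu$
is the $W$--invariant polynomial which is monic and triangular for the dominance
order, and orthogonal to all lower orbit sums for the weight
$\nabla=\prod_{\a\in R}(e^\a;q)_\infty/(te^\a;q)_\infty$. Put
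$$
\Sym f=\sum_{w\in W}w\Big(f\prod_{\a\in R^+}\frac{1-te^{-\a}}{1-e^{-\a}}\Big).
$$
The following is well known.

\begin{Lm}\label{sym}
If $\mu$ is dominant then $\Sym E_\mu=W_\mu(t)P_\mu$.
\end{Lm}
\begin{proof}
We have $K=\nabla\prod_{\a\in R^+}(1-te^{-\a})/(1-e^{-\a})$, so
$|W|\,[Kfg]=[\nabla\Sym(f)g]$ for $W$--invariant $g$. Hence $\Sym E_\mu$ is
orthogonal to the lower orbit sums. The polynomial $E_\mu-e^\mu$ involves only
lower orbits, and $\Sym e^\mu=W_\mu(t)P_\mu(0,t)$. Therefore $\Sym E_\mu$ is
triangular with leading coefficient $W_\mu(t)$.
\end{proof}

\subsection{}
For $0\le i\le n$ and $m\in\Z$ define an operator on $\Z[t][\widehat Q]$ by
\begin{equation}\label{DL}
T_i^{(m)}f=\frac{1-te^{\a_i}}{1-e^{\a_i}}\,s_i(f)
+\frac{(1-t)e^{m\a_i}}{1-e^{-\a_i}}\,f .
\end{equation}
For $m=0$ this is the Demazure--Lusztig operator. Part (i) of the next lemma is
a variant of the unitarity on which \cite{ion} is based.

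\begin{Lm}\label{adjoint}
{\rm(i)} $[K\,(T_i^{(m)}f)\,g]_0=[K\,f\,(T_i^{(m)}g)]_0$.

{\rm(ii)} For real $a$, the polynomial $T_i^{(\fl a)}e^\eta$ is a combination of
monomials $e^{\eta+j\a_i}$ with $j$ between $-\<\eta,\a_i^\vee\>$ and $a$.
\end{Lm}
\begin{proof}
The series $K_i=K(1-te^{\a_i})/(1-e^{\a_i})$ is $s_i$--invariant, and
$$
K\,T_i^{(m)}f=K_i\,s_i(f)-K_i\,\frac{(1-t)e^{(m+1)\a_i}}{1-te^{\a_i}}\,f .
$$
After multiplying by $g$ and applying $[\,\cdot\,]_0$, both terms are symmetric
in $f$ and $g$. This proves (i). Part (ii) is read off from
$$
T_i^{(m)}e^\eta=te^{s_i\eta}
+(1-t)\frac{e^{s_i\eta}-e^{\eta+(m+1)\a_i}}{1-e^{\a_i}} .\qedhere
$$
\end{proof}

\subsection{}
For a word $\ii$ and a real weight $\La$ set
$$F(\ii,\La)=T_{i_1}^{(\fl{a_1})}\cdots T_{i_l}^{(\fl{a_l})}(1).$$
These polynomials satisfy an approximate form of triangularity and
orthogonality.

\begin{Lm}\label{norms}
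Assume that $w(\ii)^{-1}\La$ is dominant, and let $\eta\in\widehat Q$.

{\rm(i)} If $e^\eta$ occurs in $F(\ii,\La)$, then $|\La+\eta|^2\le|\La|^2$.

{\rm(ii)} If $|\La+\eta|^2<|\La|^2$, then $[K\,F(\ii,\La)\,e^{-\eta}]_0=0$.
\end{Lm}
\begin{proof}
We use induction on $l$. For $l=0$, part (i) is trivial. If
$[Ke^{-\eta}]_0\ne0$ then $\eta\in\widehat Q_+$, so
$|\La+\eta|^2-|\La|^2=2(\La,\eta)+|\eta|^2\geq0$. This gives (ii).

For $l>0$ write $s=s_{i_1}$, $\a=\a_{i_1}$ and $T=T_{i_1}^{(\fl{a_1})}$. Then
$F(\ii,\La)=TF(\ii',s\La)$ and $s\La=\La+a_1\a$. Since $|\a|^2>0$, the function
$|\cdot|^2$ is at most $|y|^2$ on any segment $[y,sy]$.

By Lemma \ref{adjoint}(ii), $Te^\eta$ is a combination of monomials $e^{\eta'}$
with $\La+\eta'\in[y,sy]$ for $y=s\La+\eta$. This proves (i). Likewise
$Te^{-\eta}$ is a combination of monomials $e^{-\eta'}$ with
$s\La+\eta'\in[y,sy]$ for $y=\La+\eta$. Together with Lemma \ref{adjoint}(i)
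this proves (ii).
\end{proof}

\section{Logarithmic forms and Bott--Samelson varieties}

\subsection{}
By a \emph{pair} $(Y,E)$ we mean a smooth projective $\I$--variety with an
$\I$--stable simple normal crossing divisor. The action of $\n$ gives an
invariant section $v$ of $T_Y(-\log E)$ on $Y\times\n$. For an equivariant line
bundle $\Lc$ on $Y$, let $\A(Y,E,\Lc)$ be the Koszul complex of $v$ twisted by
$\Lc$. Its term in cohomological degree $-p$ is
$$\Lc\otimes\Omega^p_Y(\log E)\otimes S\<p\>,$$
and the differential is contraction with $v$. Put
$$\CC(Y,E,\Lc)=R\Gamma(Y,\A(Y,E,\Lc)),$$
a complex of graded $\I$--equivariant $S$--modules. Pullback of forms along
equivariant maps commutes with the differentials.

Let $F$ be a component of $E$ and $E_F=(E-F)|_F$. Residues anticommute with
contraction, so there are exact sequences
\begin{gather}
0\to\A(Y,E-F,\Lc)\to\A(Y,E,\Lc)\to\A(F,E_F,\Lc|_F)[1]\<1\>\to0,\label{res1}\\
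0\to\A(F,E_F,\Lc|_F)\to\A(Y,E,\Lc)|_F\to\A(F,E_F,\Lc|_F)[1]\<1\>\to0.\label{res2}
\end{gather}

The following invariance properties are standard.

\begin{Lm}\label{inv}
Let $f:(Y',E')\to(Y,E)$ be an equivariant morphism.

{\rm(i)} Suppose that $f$ is a $\PP^1$--bundle and that $E'$ is the sum of
$f^{-1}E$ and a section. Then $\CC(Y,E,\Lc)\simeq\CC(Y',E',f^*\Lc)$.

{\rm(ii)} Suppose that $f$ is an isomorphism over $Y\setminus E$ and that
$E'=(f^{-1}E)_{\rm red}$. For every real divisor $D$ supported on $E$,
$$\CC(Y,E,\Oc(\fl D))\simeq\CC(Y',E',\Oc(\fl{f^*D})).$$
\end{Lm}
\begin{proof}
It suffices to show that pullback of $p$--forms is a quasi--isomorphism onto the
derived direct image, for each $p$. In (i) the cokernel of pullback is a sum of
copies of $\Oc(-1)$ on each fiber, hence acyclic.

For $D=0$, part (ii) is \cite[Lemmes 1.2, 1.5]{ev}. For general $D$, first let
$f$ be the blow--up of a smooth center of codimension $c$ which has normal
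crossings with $E$ and lies on exactly $k\geq1$ of its components. If $F$ is the
exceptional divisor, then $\fl{f^*D}=f^*\fl D+eF$ with $0\le e\le k-1$. On a
fiber $\PP^{c-1}$ of $F$, the bundle $\Omega^1_{Y'}(\log E')$ is filtered by
trivial bundles and by the logarithmic cotangent bundle of $k$ coordinate
hyperplanes, which is $\Oc^{k-1}\oplus\Oc(-1)^{c-k}$. Hence for $1\le j\le k-1$
the bundle $\Omega^p_{Y'}(\log E')(jF)$ is filtered on that fiber by line
bundles of degrees between $1-c$ and $-1$, and is acyclic there. So the twist by
$eF$ does not change the direct image, and the case $D=0$ applies.

For arbitrary $f$, Hironaka's theorem gives maps $Y_3\to Y_2\to Y'\to Y$ such
that $Y_2\to Y$ and $Y_3\to Y'$ are composites of blow--ups of this kind. Of the
three consecutive pullback maps, the composite of the first two and the
composite of the last two are isomorphisms. Hence all three are.
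\end{proof}

\subsection{}
For any word $\ii$ let
$$Z(\ii)=\Pc_{i_1}\times^\I\cdots\times^\I\Pc_{i_l}/\I .$$
The divisor $\pa_k$ on which the $k$--th factor lies in $\I$ is the variety of
the word with $i_k$ omitted. The sum $\pa=\sum\pa_k$ has simple normal
crossings, and its complement $Z^\circ$ is an affine space. For
$\eta\in\widehat P$ let $\Lc_k(\eta)$ be the line bundle induced by $\C_\eta$
from the $k$--th copy of $\I$, with $\Lc_0(\eta)=\Oc\otimes\C_\eta$. On
$\Pc_i/\I=\PP^1$ one checks that
\begin{equation}\label{line}
\Lc_k(\eta)\cong\Oc\big(\<\eta,\a_{i_k}^\vee\>\pa_k\big)\otimes\Lc_{k-1}(s_{i_k}\eta),
\qquad
\Oc(\pa_k)|_{\pa_k}\cong\Lc_{k-1}(\a_{i_k})|_{\pa_k}.
\end{equation}
For a real weight $\La$ put
$$
D(\La)=\sum_k a_k\pa_k,\qquad
\CC(\ii,\La)=\CC\big(Z(\ii),\pa,\Oc(\fl{D(\La)})\big).
$$
Iterating (\ref{line}) gives
\begin{gather}
\Lc_l(w(\ii)^{-1}\La)\cong\Oc(D(\La))\otimes\C_\La\qquad(\La\in\widehat P),
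\label{line2}\\
\Oc(\pa_k)|_{\pa_k}\cong
\Oc\Big(-\sum_{j<k}\<\b_k,\b_j^\vee\>\pa_j\Big)\Big|_{\pa_k}\otimes\C_{\b_k}.
\label{normal}
\end{gather}

The projection $Z(\ii)\to\Pc_{i_1}/\I$ has fiber $Z(\ii')$. In the localization
formula for the base, the two fixed points contribute the two terms of
(\ref{DL}). By induction the Euler characteristic of $\CC(\ii,\La)$ is
\begin{equation}\label{char}
\ch\CC(\ii,\La)=F(\ii,\La)\,\Sigma .
\end{equation}
If $\fl{D(\La)}=0$, then Lemma \ref{inv}(i), applied $l$ times, gives
$\CC(\ii,\La)\simeq S$.

\subsection{}
When no $a_k$ is an integer, the complex depends essentially only on $w(\ii)$.

\begin{Lm}\label{reduce}
Assume that no $a_k$ is an integer, and let $\mathbf j$ be a reduced word for
$w(\ii)$. Then $\CC(\ii,\La)\simeq\CC(\mathbf j,\La)\<c\>$ with
$2c=l-\ell(w(\ii))$. The numbers attached to $(\mathbf j,\La)$ are among the
$a_k$.
\end{Lm}
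\begin{proof}
By Tits' theorem, $\mathbf j$ is obtained from $\ii$ by braid moves and by
deleting pairs of adjacent equal letters. A braid move permutes the $a_k$, and a
deletion removes two of them. We treat the two operations in turn.

A braid move identifies the open parts $Z^\circ$ of the two varieties,
equivariantly and compatibly with their maps to the affine flag variety. Choose
an equivariant pair $Y$ which dominates both and is an isomorphism over
$Z^\circ$. For integral $\La$, (\ref{line2}) shows that each of the two divisors
$D(\La)$ is the divisor of a trivialization over $Z^\circ$ of one and the same
line bundle from the flag variety. Units on $Z^\circ$ are constant, so the two
divisors have the same pullback to $Y$. By linearity this holds for real $\La$,
and Lemma \ref{inv}(ii) applies.

Now let $i_k=i_{k+1}$, so that $a_{k+1}=-a_k$. Multiplying the $k$--th and
$(k+1)$--st factors gives a $\PP^1$--bundle $Z(\ii)\to Z_1$, where $Z_1$ belongs
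to the word with one of the two letters deleted. The divisors $\pa_k$ and
$\pa_{k+1}$ are sections of it. They meet transversally over the $k$--th
boundary divisor $Z_2\subset Z_1$, which belongs to the word with both letters
deleted. The other $\pa_j$ are pulled back from $Z_1$.

Let $Y$ be the blow--up of $\pa_k\cap\pa_{k+1}$, with exceptional divisor $E_0$
and total boundary $E$, and let $\pi:Y\to Z_1$ be the projection. We have
$\pi^{-1}Z_2=E_0\cup F$, where $F$ is a $\PP^1$--bundle over $Z_2$ with section
$E_0\cap F$. The strict transforms of the two sections meet $E_0$ and miss $F$.
Let $\Lc$ be the line bundle of the integer part of the pullback of $D(\La)$.
This pullback has coefficient $0$ along $E_0$. By Lemma \ref{inv}(ii),
$\CC(\ii,\La)\simeq\CC(Y,E,\Lc)$.

The map $\pi$ is logarithmically smooth for the divisor $E+F$. Its relative
logarithmic cotangent bundle $\omega$ has degree $0$ on smooth fibers, and
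degrees $(1,-1)$ on the components in $(E_0,F)$ of a singular fiber. Since
$\fl{a_k}+\fl{-a_k}=-1$, the corresponding degrees of $\Lc$ are $-1$ and
$(-1,0)$. Those of $\Lc\otimes\omega$ are $-1$ and $(0,-1)$. So both $\Lc$ and
$\Lc\otimes\omega$ are acyclic on every fiber, and $\CC(Y,E+F,\Lc)=0$. Now
(\ref{res1}) gives
$$\CC(Y,E,\Lc)\simeq\CC(F,E|_F,\Lc|_F)\<1\>.$$
The bundle $\Lc|_F$ is the pullback from $Z_2$ of
$\Oc(\sum_{j\ne k,k+1}\fl{a_j}\pa_j)$. Lemma \ref{inv}(i) completes the proof.
\end{proof}

For admissible $\La$ we may therefore write $\CC(\La)$ and $F(\La)$ for
$\CC(\ii,\La)$ and $F(\ii,\La)$, where $\ii$ is any reduced word of $w_\La$.
Both are locally constant in $\La$.

\subsection{}
The next lemma describes what happens at a wall.

\begin{Lm}\label{wall}
Let $\La$ be regular, and suppose that exactly one $\b\in\Pi(\La)$ has
$a_\b(\La)=m\in\Z$. Let $\La^+$ and $\La^-$ be nearby weights with $a_\b>m$ and
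$a_\b<m$ respectively. Then $\La'=\La+m\b$ is admissible, and
$\ell(w_{\La'})<\ell(w_\La)$. There are distinguished triangles
$$
\CC(\La^-)\to\CC(\La^+)\to\mathsf Q,\qquad
\CC'\to\mathsf Q\to\CC'[1]\<1\>,
$$
where $\CC'=\CC(\La')\otimes\C_{m\b}\<c\>$ for some $c\geq0$.
\end{Lm}
\begin{proof}
Choose a reduced word $\ii$ of $w_\La$, with $\b=\b_k$, and let
$\Lc=\Oc(\fl{D(\La)})$. The complexes $\CC(\La^+)$ and $\CC(\La^-)$ are computed
with $\Lc$ and $\Lc(-\pa_k)$. This gives the first triangle, with
$\mathsf Q=R\Gamma(\A(Z(\ii),\pa,\Lc)|_{\pa_k})$. The sequence (\ref{res2})
gives the second, with $\CC'$ the complex of $\pa_k$ and $\Lc|_{\pa_k}$.

Let $\ii^k$ be $\ii$ with its $k$--th letter omitted. Then
$w(\ii^k)=s_\b w_\La$ and $\La'=s_\b\La$, so $w(\ii^k)=w_{\La'}$. The numbers
attached to $(\ii^k,\La')$ are $a_j-m\<\b_k,\b_j^\vee\>$ for $j<k$, and $a_j$
for $j>k$. None of them is an integer. By (\ref{normal}),
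$\CC'\simeq\CC(\ii^k,\La')\otimes\C_{m\b}$. Now apply Lemma \ref{reduce}.
\end{proof}

\subsection{}
Induction to a minimal parabolic subgroup can absorb the first letter of a word.

\begin{Lm}\label{absorb}
Let $i=i_1$, and let $\eta\in\widehat P$ satisfy
$\fl{a_1}=-\<\eta,\a_i^\vee\>$. Then
$$
\Ind_\I^{\Pc_i}\big(\CC(\ii,\La)\otimes\C_\eta\big)\simeq
\Ind_\I^{\Pc_i}\big(\CC(\ii',s_i\La)\otimes\C_{s_i\eta}\big).
$$
\end{Lm}
\begin{proof}
Write $Z=Z(\ii)$ and $Z'=Z(\ii')$. Let $y:Z\to\PP^1=\Pc_i/\I$ be the projection
and $o\in\PP^1$ the base point. For $x\in\PP^1$ let $\n_x$ be the corresponding
conjugate of $\n$. All the $\n_x$ contain the Lie algebra $\mathfrak u$ of the
prounipotent radical of $\Pc_i$ with codimension one, and two distinct ones meet
in $\mathfrak u$. Put
\begin{align*}
X&=\Pc_i\times^\I(Z'\times\n)=\{(z,\zeta)\mid z\in Z,\ \zeta\in\n_{y(z)}\},\\
Y&=\{(x,z,\zeta)\in\PP^1\times X\mid\zeta\in\n_x\},
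\end{align*}
with $Y$ reduced. Let $\A'$ be the complex of vector bundles on $X$ induced by
the Koszul complex of $(\ii',s_i\La)$ tensored with $\C_{s_i\eta}$. The right
hand side of the lemma is $R\Gamma(X,\A')$.

Locally $Y$ is given by $u(\zeta)(x-y(z))=0$, where $u$ is a coordinate on
$\n_{y(z)}/\mathfrak u$. It is thus a divisor of relative degree one in
$\PP^1\times X$. Hence the projection $p:Y\to X$ satisfies $Rp_*\Oc_Y=\Oc_X$,
and $R\Gamma(X,\A')\simeq R\Gamma(Y,p^*\A')$. Moreover $Y=\Pc_i\times^\I Y_o$,
where $Y_o\subset Z\times\n$ is the fiber over $x=o$. It remains to show that
$\CC(\ii,\La)\otimes\C_\eta\simeq R\Gamma(Y_o,p^*\A')$.

By (\ref{line}) and the hypothesis, $\Oc(\fl{D(\La)})\otimes\C_\eta$ is the line
bundle on $Z$ induced by $\Oc(\fl{D(s_i\La)})\otimes\C_{s_i\eta}$ on $Z'$.
Consider the exact sequence
$$
0\to T_{Z/\PP^1}(-\log(\pa-\pa_1))\to T_Z(-\log\pa)\to y^*T_{\PP^1}(-o)\to0 .
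$$
The vector field on $\PP^1$ of an element of $\n\setminus\mathfrak u$ has a
double zero at $o$. So the image of $v$ in the last bundle has zero scheme
exactly $Y_o$, and is a regular section. Along $Y_o$ the section $v$ is
vertical, and it is the section which defines $\A'$. Restriction to $Y_o$ and to
relative forms is therefore a map from the Koszul complex on $Z\times\n$ to
$p^*\A'|_{Y_o}$. Splitting the sequence locally shows that it is a
quasi--isomorphism.
\end{proof}

\section{Positivity}

\subsection{}
We first show that the complexes $\CC(\La)$ are modules.

\begin{Thm}\label{module}
If $\La$ is admissible, then $\CC(\La)$ has cohomology only in degree zero. The
weights of $M(\La)=H^0(\CC(\La))$ lie in $\widehat Q_+$, and its zero weight
space is $\C$, in degree $t^0$.
\end{Thm}
\begin{proof}
We use induction on $\ell(w_\La)$, and may assume $\La$ generic. Fix a reduced
word of $w_\La$ and let $\tau$ increase from $0$ to $\infty$. At each value of
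$\tau>0$, at most one of the positive numbers $\tau a_k$ is an integer. So the
complexes $\CC(\tau\La)$ form a sequence $\CC_0\to\CC_1\to\cdots$ with
$\CC_0\simeq S$, in which each map is as in Lemma \ref{wall}.

By the induction hypothesis, the cone of each map has cohomology only in degrees
$-1$ and $0$, with weights in $\widehat Q_+\setminus\{0\}$. The long exact
sequences show, starting from $\CC_0$, that $H^j(\CC_h)=0$ for all $h$ and all
$j>0$. They also give the assertions on weights.

For $j<0$ the same sequences show that each map
$H^j(\CC_h)\to H^j(\CC_{h+1})$ is injective. Since all $a_k$ are positive, the
direct limit of these groups is the cohomology of the Koszul complex on
$Z^\circ\times\n$. The word is reduced, so $Z^\circ$ is an affine Schubert cell,
and $\n$ maps onto each of its tangent spaces. Thus $v$ is a regular section on
the affine scheme $Z^\circ\times\n$, and the limit vanishes for $j<0$. Hence
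$H^j(\CC_h)=0$ for all $h$.
\end{proof}

By (\ref{char}) we have $\ch M(\La)=F(\La)\Sigma$. In particular $F(\La)$ is
supported on $\widehat Q_+$, and its coefficient of $e^0$ is $1$.

\subsection{}
Let $J$ and $\Phi$ be as in either case of \S\ref{functors}.

\begin{Thm}\label{vanish}
Let $\La$ be admissible and $\eta\in\widehat P$. If $\eta-\La$ is $J$--dominant,
then $\Phi(M(\La)\otimes\C_\eta)$ has no cohomology in positive degrees.
\end{Thm}
\begin{proof}
We again use induction on $\ell(w_\La)$. After a small change we may assume that
$\La$ is generic and that $\<\eta-\La,\a_i^\vee\>>0$ for all $i\in J$. Let
$\tau_0\in[0,1)$ be the least $\tau\geq0$ for which $\eta-\tau\La$ is
$J$--dominant. Then $\eta-\tau\La$ is $J$--dominant on all of $[\tau_0,1]$.

Suppose that $\tau\La$ lies on a wall $a_\b=m$, with $\b\in\Pi(\La)$ and
$\tau_0<\tau<1$. After tensoring with $\C_\eta$, the module $\CC'$ of Lemma
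\ref{wall} becomes a shift in $t$ of
$$M(\tau\La+m\b)\otimes\C_{\eta+m\b}.$$
The difference of the two weights is $\eta-\tau\La$, so the induction hypothesis
applies to it. Hence $\Phi(\mathsf Q\otimes\C_\eta)$ lives in degrees $\le0$,
and the desired vanishing passes from the lower side of the wall to the upper
side. It is therefore enough to prove it for $\tau\La$ with $\tau$ slightly
larger than $\tau_0$.

If $\tau_0=0$, then $M(\tau\La)=S$ and $\eta$ is $J$--dominant, so Theorem
\ref{base} applies.

If $\tau_0>0$, there is an $i\in J$ with $\<\eta-\tau_0\La,\a_i^\vee\>=0$ and
$\<\La,\a_i^\vee\><0$. Choose a reduced word $\ii$ of $w_\La$ beginning with
$i$. Then $\tau_0a_1=-\<\eta,\a_i^\vee\>$ is an integer. By genericity no other
$\tau_0a_k$ is an integer, so $s_i\tau_0\La$ is admissible. For $\tau$ slightly
larger than $\tau_0$ we have $\CC(\tau\La)=\CC(\ii,\tau_0\La)$, and Lemma
\ref{absorb} gives
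$$
\Phi\big(M(\tau\La)\otimes\C_\eta\big)\simeq
\Phi\big(M(s_i\tau_0\La)\otimes\C_{s_i\eta}\big).
$$
The weight $s_i(\eta-\tau_0\La)=\eta-\tau_0\La$ is $J$--dominant, and the Weyl
group element has become shorter. The induction hypothesis applies.
\end{proof}

\subsection{}
We obtain Macdonald polynomials by letting the level tend to zero.

\begin{Thm}\label{limit}
For every $\l\in P$ there is a graded $\I$--equivariant $S$--module $\M_\l$ with
the following properties.
\begin{enumerate}
\item[(i)] $\ch\M_\l=E_\l(q,t)\,\Sigma$.
\item[(ii)] In case {\rm(I)}, $\Phi(\M_\l)$ has no cohomology in positive
degrees.
\item[(iii)] In case {\rm(II)}, with $L$ of level $r\geq 1$, the same holds for
$\Phi(\M_\l\otimes\C_{r\La_0-j\d})$ for every $j\in\Z$.
\end{enumerate}
\end{Thm}
\begin{proof}
Choose a small regular dominant $\xi\in\h^*_{\mathbb R}$ such that
$1,\<\xi,\a_1^\vee\>,\dots,\<\xi,\a_n^\vee\>$ are linearly independent over
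$\mathbb Q$. For small $\kappa>0$ put
$$\La_\kappa=\l-\xi+\kappa\La_0 .$$
For $\b=\a+k\d\in\R^+$ we have
$a_\b(\La_\kappa)=-\<\l-\xi,\a^\vee\>-2k\kappa/|\a|^2$. As $\kappa$ decreases to
$0$, this number is nondecreasing and bounded. By the choice of $\xi$, at most
one $a_\b(\La_\kappa)$ is an integer for any given $\kappa$. So $\La_\kappa$ is
admissible except on a discrete set of values of $\kappa$, at each of which a
single $a_\b$ passes through an integer $m\geq0$.

If $m=0$, the word acquires a new last letter, whose number has integer part
zero. By Lemma \ref{inv}(i) the module does not change. If $m\geq1$, Lemma
\ref{wall} gives a map from the old module to the new one. By Theorem
\ref{module} this map is an isomorphism in all $q$--degrees less than $k$. Each
$k$ occurs finitely often, so the direct system stabilizes in every
$q$--degree. Define
$$\M_\l=\varinjlim_{\kappa\to0}M(\La_\kappa)\otimes\C_\l .$$

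The weight $\l+r\La_0-j\d-\La_\kappa=\xi+(r-\kappa)\La_0-j\d$ is dominant for
$\a_1,\dots,\a_n$. It is also dominant for $\a_0$ when $r\ge1$. Cohomology
commutes with direct limits, so (ii) and (iii) follow from Theorem \ref{vanish}.

For (i) we must show that $f_\kappa=e^\l F(\La_\kappa)$ tends to $E_\l$ in the
$q$--adic topology. Consider the finite set
$$\Gamma=\{\gamma\in\l+Q\ \mid\ |\gamma-\xi|<|\l-\xi|\}.$$
For $\eta=\gamma-\l+j\d$ with $\gamma\in\l+Q$, we have
\begin{equation}\label{ball}
|\La_\kappa+\eta|^2-|\La_\kappa|^2=|\gamma-\xi|^2-|\l-\xi|^2+2\kappa j .
\end{equation}
By the choice of $\xi$, the equality $|\gamma-\xi|=|\l-\xi|$ forces $\gamma=\l$.
Lemma \ref{norms}(i) and the remark after Theorem \ref{module} now give
$$f_\kappa\in e^\l+\sum_{\gamma\in\Gamma}\Z[q,t]\,e^\gamma .$$
Fix $N$. For small $\kappa$, the quantity (\ref{ball}) is negative for all
$\gamma\in\Gamma$ and all $j<N$. By Lemma \ref{norms}(ii),
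$$[K f_\kappa e^{-\gamma}]\equiv0\pmod{q^N}\qquad(\gamma\in\Gamma).$$

Since $\xi$ is small and regular dominant, $\gamma'<\gamma$ implies
$|\gamma'-\xi|<|\gamma-\xi|$ for all $\gamma\in\Gamma\cup\{\l\}$. By
\S\ref{mac}, $E_\l-e^\l$ is therefore supported on $\Gamma$, and the $E_\gamma$
with $\gamma\in\Gamma$ have the same span as the $e^\gamma$. Thus
$[KE_\l e^{-\gamma}]=0$ for all $\gamma\in\Gamma$.

The matrix $([Ke^{\gamma-\gamma'}])_{\gamma,\gamma'\in\Gamma}$ has entries in
$\Z[t][[q]]$. Modulo $q$ it is unitriangular for the dominance order, so it is
invertible over this ring. It follows that $E_\l$ has coefficients in
$\Z[t][[q]]$, and that $f_\kappa\equiv E_\l\pmod{q^N}$.
\end{proof}

\subsection{}
We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{main1}]
Write $\Sigma=\Sigma_0\prod_{\a\in R^+}(1-te^{-\a})$, where
$$\Sigma_0=(qt;q)_\infty^{-n}\prod_{\a\in R}(te^\a;q)_\infty^{-1}$$
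is $W$--invariant. By Theorem \ref{limit}(i), formula (\ref{eulerI}) and Lemma
\ref{sym}, the Euler characteristic of $\Ind_\I^\Pc\M_\mu$ is
$$\Sigma_0\Sym E_\mu=\Sigma_0\,W_\mu(t)\,P_\mu .$$
By Theorem \ref{limit}(ii) this is the character of the bigraded $G$--module
$\operatorname{Ind}_\I^\Pc\M_\mu$. So $\mathsf K_{\l\mu}(q,t)$ is the bigraded
multiplicity of $V_\l$ in that module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Part (a) is Theorem \ref{limit}(i). For part (b), note that
$$(q;q)_\infty^n\prod_{\b\in\R^+}(1-e^\b)\cdot\Sigma
=\frac{(q;q)_\infty^n}{(qt;q)_\infty^n}\,K .$$
By (\ref{eulerII}), the coefficient of $q^j$ in the series of (b) is the Euler
characteristic of $\Phi(\M_\l\otimes\C_{r\La_0-j\d})$. By Theorem
\ref{limit}(iii) it is the graded dimension of
$(L^\vee\otimes\M_\l\otimes\C_{r\La_0-j\d})^\I$.
\end{proof}

\subsection{}
Let us illustrate the construction for $\mathfrak{sl}_2$, with fundamental
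weight $\omega$ and $\l=-\omega$. The set $\Pi(\La_\kappa)$ consists of roots
$\a+k\d$. The first $N$ of the numbers $a_k$ have integer part $1$ and the
others have integer part $0$, where $N\to\infty$ as $\kappa\to0$. Formula
(\ref{DL}) gives
$$
F(\La_\kappa)=1+(1-t)e^\a\big(1+qt+\cdots+(qt)^{N-1}\big).
$$
In the limit we recover
$$
E_{-\omega}=e^{-\omega}+\frac{1-t}{1-qt}\,e^\omega
=\frac{e^{-\omega}(1-te^{\a_1})+e^{\omega}(1-te^{\a_0})}{1-qt}.
$$
The last expression makes Theorem \ref{main2}(a) visible: each negative term is
cancelled by a factor of $\Sigma$, and the affine simple root is needed as well
as the finite one.

\subsection{}
We end with a question which we have not settled. Let $d_1,\dots,d_n$ be the
degrees of the basic invariants of $\g$, and $\rho^\vee$ the half sum of the
positive coroots. We expect that Theorem \ref{main1} can be sharpened, in that
already
$$
\frac{P_\mu}{t^{\<\mu,\rho^\vee\>}P_\mu(t^{\rho^\vee})}\cdot
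\frac{\prod_{i=1}^n(t^{d_i};q)_\infty}
{(t;q)_\infty^n\prod_{\a\in R}(te^\a;q)_\infty}
$$
is a positive combination of Weyl characters. The second factor is the
character of the ring of functions on the arc space of the nilpotent cone. The
two specializations $q=0$ and $t=0$ are the same as in Theorem \ref{main1}. A
proof would presumably show that $\M_\mu$ is free over a polynomial ring of
endomorphisms, in the manner of Kostant's separation of variables.

\begin{thebibliography}{99}

\bibitem{br} R. Bezrukavnikov and S. Riche, Affine braid group actions on
derived categories of Springer resolutions, \emph{Ann. Sci. \'Ec. Norm.
Sup\'er.} 45 (2012).

\bibitem{bfs} A. Braverman, M. Finkelberg and J. Shiraishi, Macdonald
polynomials, Laumon spaces and perverse coherent sheaves, \emph{Contemp. Math.}
610 (2014).

\bibitem{broer} B. Broer, Line bundles on the cotangent bundle of the flag
variety, \emph{Invent. Math.} 113 (1993).

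\bibitem{chariion} V. Chari and B. Ion, BGG reciprocity for current algebras,
\emph{Compos. Math.} 151 (2015).

\bibitem{ckl} H. Choi, D. Kim and S. J. Lee, Lusztig $q$--weight multiplicities
and Kirillov--Reshetikhin crystals, arXiv:2412.20757.

\bibitem{dv} D. Davis and K. Vilonen, Unitary representations of real groups and
localization theory for Hodge modules, arXiv:2309.13215.

\bibitem{ev} H. Esnault and E. Viehweg, Rev\^etements cycliques, in
\emph{Algebraic threefolds}, Lecture Notes in Math. 947, Springer, 1982.

\bibitem{fgt} S. Fishel, I. Grojnowski and C. Teleman, The strong Macdonald
conjecture and Hodge theory on the loop Grassmannian, \emph{Ann. of Math.} 168
(2008).

\bibitem{grry} A. Gadde, L. Rastelli, S. Razamat and W. Yan, Gauge theories and
Macdonald polynomials, \emph{Comm. Math. Phys.} 319 (2013).

\bibitem{gill} T. Gerber, B. Ion, C. Lecouvey and C. Lenart, Quantized
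Howe--type dualities via Koornwinder polynomials and the $X=K$ phenomenon,
arXiv:2607.03966.

\bibitem{haiman} M. Haiman, Hilbert schemes, polygraphs and the Macdonald
positivity conjecture, \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem{hesselink} W. Hesselink, Characters of the nullcone, \emph{Math. Ann.}
252 (1980).

\bibitem{iondem} B. Ion, Nonsymmetric Macdonald polynomials and Demazure
characters, \emph{Duke Math. J.} 116 (2003).

\bibitem{ion} B. Ion, The Cherednik kernel and generalized exponents,
\emph{Int. Math. Res. Not.} (2004).

\bibitem{kw} J. Koncki and A. Weber, Hecke algebra action on twisted motivic
Chern classes and K--theoretic stable envelopes, preprint, 2023.

\bibitem{kostant} B. Kostant, Lie group representations on polynomial rings,
\emph{Amer. J. Math.} 85 (1963).

\bibitem{kumar} S. Kumar, \emph{Kac--Moody groups, their flag varieties and
representation theory}, Progr. Math. 204, Birkh\"auser, 2002.

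\bibitem{lnsss} C. Lenart, S. Naito, D. Sagaki, A. Schilling and M. Shimozono, A
uniform model for Kirillov--Reshetikhin crystals II, \emph{Int. Math. Res.
Not.} (2017).

\bibitem{lusztig} G. Lusztig, Singularities, character formulas, and a
$q$--analog of weight multiplicities, \emph{Ast\'erisque} 101--102 (1983).

\bibitem{macbook} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal
polynomials}, Cambridge Tracts in Math. 157, 2003.

\bibitem{ssv} S. Sahi, J. Stokman and V. Venkateswaran, Quasi--polynomial
representations of double affine Hecke algebras, arXiv:2204.13729.

\bibitem{slofstra} W. Slofstra, A Brylinski filtration for affine Kac--Moody
algebras, \emph{Adv. Math.} 229 (2012).

\bibitem{song} J. Song, Macdonald index and chiral algebra, \emph{J. High Energy
Phys.} (2017).

\bibitem{yee} W. L. Yee, The signature of the Shapovalov form on irreducible
Verma modules, \emph{Represent. Theory} 9 (2005).

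\end{thebibliography}

\end{document}
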